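\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{demo}{\noindent{\bf Proof.}}{\hfill\rule{4pt}{6pt}\medskip}
\newcommand{\done}{\hfill\rule{4pt}{6pt}\medskip}

\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\GG{{\mathbf G}}
\def\OO{{\mathcal O}}
\def\hgt{\operatorname{ht}}
\def\supp{\operatorname{supp}}
\def\vol{\operatorname{vol}}
\def\reg{{\rm reg}}
\def\Lip{{\rm Lip}}
\def\RCom#1#2{#1/\kern-3pt/#2}

\title[The Margulis-Zimmer Conjecture]{Commensurated Subgroups of Arithmetic Groups:
a Proof of the Margulis-Zimmer Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

\noindent{\bf The Margulis-Zimmer conjecture.} A subgroup $\Lambda$ of a group $\Gamma$ is {\it commensurated} if it is commensurable with each of its conjugates. By Margulis' Normal Subgroup Theorem ({\bf NST}), an infinite normal subgroup of a higher rank $S$-arithmetic group has finite index. Commensurated subgroups are more plentiful, because one may impose integrality at some of the places of $S$, as in $SL_n(\ZZ)<SL_n(\ZZ[\frac1p])$. Margulis and Zimmer conjectured in the late 1970's that nothing else occurs. We use the formulation given by Shalom and Willis \cite{SW}.

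\begin{definition}\label{def:setup}
Fix a global field $K$, with set of archimedean places $V^\infty$, and a simply connected, absolutely almost simple $K$-group $\GG$. Let $S\supseteq V^\infty$ be a set of places, possibly infinite, and $\OO_S$ the ring of $S$-integers. A subgroup $\Gamma<\GG(K)$ is {\bf $S$-arithmetic} if it is commensurable with $\GG(\OO_S)$, and its {\bf rank} is $\sum_{v\in S}{\rm rank}_{K_v}\GG$. A subgroup of $\Gamma$ is {\bf standard} if it is $S'$-arithmetic for some $V^\infty\subseteq S'\subseteq S$.
\end{definition}

\noindent{\bf Conjecture (Margulis-Zimmer):} If $\Gamma$ has rank at least $2$, then every infinite commensurated subgroup of $\Gamma$ is standard.

\medskip

Venkataramana \cite{Ve} proved this for $\GG(\ZZ)$ when the $\QQ$-rank is at least $2$. Shalom and Willis \cite{SW} proved it for Chevalley groups over number fields, apart from ${\bf SL}_2$ over $\QQ$ and the imaginary quadratic fields. Recently the three authors together \cite{SVW} treated the $K$-isotropic groups over number fields whose group of integral points already has rank at least $2$, as well as higher rank Chevalley groups over function fields when $S$ is a single place. Each of these proofs uses unipotent elements of $\Gamma$, so none applies to a cocompact lattice. Fisher, Mj and van Limbeek \cite{FMvL} do allow cocompact lattices, but for commensurated subgroups which are assumed to be normal in a rank one lattice.

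\medskip

\noindent{\bf The main results.} We prove the conjecture in full over number fields, and for most groups over function fields.

\begin{theorem}\label{thm:main}
Let $\Gamma<\GG(K)$ be $S$-arithmetic of rank at least $2$. Assume one of the following:

\noindent{\bf (a)} $K$ is a number field;

\noindent{\bf (b)} $K$ has odd characteristic and $\GG$ is $K$-anisotropic;

\noindent{\bf (c)} $K$ is any global field and ${\rm rank}_{K_v}\GG\neq1$ for all $v\in S$.

\noindent Then every infinite commensurated subgroup of $\Gamma$ is standard.
\end{theorem}

The proof makes no use of unipotent elements of $\Gamma$, nor of the presence of a non-compact archimedean place. Thus it covers the groups $\GG$ with only finitely many integral points, whose $S$-arithmetic subgroups act properly and cocompactly on products of Bruhat-Tits buildings. For example, by the arithmeticity theorem, if $F$ is {\it any} local field and $n\ge3$, then a commensurated subgroup of a lattice in $SL_n(F)$ is finite or of finite index. An irreducible lattice in $SL_2(\QQ_p)\times SL_2(\QQ_q)$ has exactly two further commensurability classes of commensurated subgroups, given by the vertex stabilizers in its two trees.

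The approach of \cite{SW} goes through the {\it outer commensurator-normalizer property}: whenever an image of the group commensurates a subgroup of an ambient group, it normalizes a commensurable one. A $p$-adic lattice never has this property, since it commensurates the compact open subgroups of the $p$-adic group. Our substitute says that in order to be normalized by $\Gamma$, up to commensurability, it is enough to be normalized by a subgroup of $\Gamma$ which may be very thin.

\begin{theorem}\label{thm:outer}
Let $\Gamma$ be as in Theorem~\ref{thm:main}, with $S$ finite and {\bf (c)} satisfied. Let $\varphi:\Gamma\to\Delta$ be a homomorphism to a countable group, and let $\Theta<\Delta$ be commensurated by $\varphi(\Gamma)$. Suppose that $\Theta$ is normalized by $\varphi(\Lambda)$, where $\Lambda<\Gamma$ is Zariski dense and is unbounded in each non-compact $\GG(K_v)$, $v\in S$. Then $\varphi(\Gamma)$ normalizes a subgroup commensurable with $\Theta$.
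\end{theorem}

As explained in \cite[\S7]{SW}, the conjecture governs homomorphisms into totally disconnected locally compact (t.d.l.c.) groups modulo their compact normal subgroups. We obtain:

\begin{theorem}\label{thm:adelic}
Let $\Gamma$ be as in Theorem~\ref{thm:main}, and let $\varphi:\Gamma\to H$ be a homomorphism with dense image in a t.d.l.c.\ group. Then one of the following holds.

\noindent{\bf 1.} $H$ is discrete and $\ker\varphi$ is finite.

\noindent{\bf 2.} The quotient of $H$ by a compact normal subgroup is the restricted product of the groups $\GG(K_v)/{\rm center}$ over a (possibly empty) set of finite places in $S$, and $\varphi$ induces the diagonal map.
\end{theorem}

\noindent{\bf On the proof.} A commensurated subgroup $\Lambda$ is the preimage of a compact open subgroup $U$ under a map $\Gamma\to H$. We study the length function
$$\ell(\gamma)=\log[\gamma U\gamma^{-1}:U\cap\gamma U\gamma^{-1}],$$
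which vanishes on $\Lambda$. In Section~\ref{sec:boundary} we attach a closed subgroup of $H$ to each point of a flag variety of the ambient group. These subgroups are measurable counterparts of the contraction groups in Willis' theory \cite{Wi,BW}. In higher rank their Haar measures have a canonical normalization, and this gives a lower bound for $\ell$ which is asymptotically sharp on typical elements.

Section~\ref{sec:drift} is the heart of the paper. If $\ell$ grows linearly on typical elements, then elements of $\Lambda$ are shortcuts. They are exponentially rare, but one can reach them by a detour in the centralizer of a singular element. We show that the detour costs less than the shortcut saves, which contradicts the lower bound. For a single shortcut this would need the centralizer to act with the optimal spectral gap, which is false in general. Using several widely separated shortcuts replaces the relevant representation by a tensor power, and then any spectral gap will do.

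It follows that $\ell$ grows sublinearly, and in Section~\ref{sec:bounded} property (T) shows that it is bounded. This step is in the spirit of the Zimmer program (cf.\ \cite{BFH}), and for lattices without property (T) it relies on Shalom's work on reduced cohomology \cite{Sh} (see also \cite{CS}). Section~\ref{sec:proof} completes the proof. Its one substantial step concerns subgroups of rank one lattices, and ends with a central extension argument like that of \cite{FMvL}. As in \cite{SW}, the NST is used and not reproved.

\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:infinite} the set $S$ is finite and the hypotheses of Theorem~\ref{thm:main} hold. Let $G$ be the product of the groups $G_v=\GG(K_v)$ over the {\it isotropic} places $v\in S$, that is, those where $G_v$ is not compact. Then $\Gamma$ is a lattice in $G$, and by strong approximation it projects densely to every proper subproduct. By the NST it has finite abelianization. We refer to \cite{Ma} for these facts and for the structure of $G$. The letter $C$, without a subscript, denotes a constant which may change from line to line.

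\subsection{The Lattice and its Spectral Gap}

Embed $\GG$ in ${\bf SL}_N$ and, using operator norms, put
$$|g|=\sum_v\log\max(\|g_v\|,\|g_v^{-1}\|),\qquad \|g-1\|=\max_v\|g_v-1\|.$$
Let $Y=\Gamma\backslash G$, with invariant probability measure $m$. The group $G$ acts on functions by $(gf)(y)=f(yg)$, and $\pi_0$ is its representation on $L^2_0(Y)$. Put $\hgt(g)=\min_{\gamma\in\Gamma}|\gamma^{-1}g|$, which is a function on $Y$, and choose a $\Gamma$-equivariant Borel map $\tau:G\to\Gamma$ with $|\tau(g)^{-1}g|=\hgt(g)$. We rely on two theorems.

\smallskip
\noindent{\bf (F1)} $\Gamma$ is finitely generated, and the word length of $\gamma$ is at most $C(1+|\gamma|)$. This is due to Lubotzky, Mozes and Raghunathan \cite{LMR}.

\smallskip
\noindent{\bf (F2)} No factor $G_v$ has almost invariant vectors in $\pi_0$. In case (c) this is property (T). For congruence subgroups it is due to Clozel \cite{Cl} in case (a) and to Mohammadi and Tamam \cite{MT} in case (b), and it passes to commensurable lattices by \cite[Lemma~3.1]{KM}.

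\smallskip
By (F2) there is an even integer $k$, fixed from now on, such that $\pi_0^{\otimes k}$ is weakly contained in the regular representation; see \cite[Chapter~5]{GN}. For a probability measure $\omega$ on $G$, let $\|\omega\|_\reg$ be its norm in the regular representation. This norm may be computed in any closed subgroup supporting $\omega$. For functions on $Y$ or $G$ put
$$\|f\|_\Lip=\sup|f|+\sup_{y,\ g\ne1}|f(yg)-f(y)|/\|g-1\|.$$
This norm is submultiplicative, and $\|gf\|_\Lip\le e^{2|g|}\|f\|_\Lip$.

\begin{lemma}\label{lem:gap}
{\bf 1.} For every probability measure $\omega$ on $G$, the norm of $\pi_0^{\otimes j}(\omega)$ is at most $\|\omega\|_\reg^{1/k}$ if $j\ge1$, and at most $\|\omega\|_\reg$ if $j\ge k$.

\noindent{\bf 2.} There is $\theta>0$ such that, for all $g\in G$ and functions $f,f'$ on $Y$,
$$\Big|\int (gf)f'-\int f\int f'\Big|\le Ce^{-\theta|g|}\|f\|_\Lip\|f'\|_\Lip.$$

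\noindent{\bf 3.} $\hgt\in L^2(Y)$.
\end{lemma}

\begin{demo}
For $j\ge k$ the representation is weakly contained in the regular one. The bound for $j\geq1$ follows by applying Jensen's inequality to the $k$-th power of a real matrix coefficient, as in \cite{Ne}. For {\bf 2}, let $\omega_t$ be the uniform measure on $\{\|g^{\pm1}-1\|\le e^{-t}\}$. Averaging by $\omega_t$ changes $f$ by at most $e^{-t}\|f\|_\Lip$, and Harish-Chandra's estimate gives $\|\omega_t*g*\omega_t\|_\reg\le Ce^{Ct-\theta_0|g|}$ with $\theta_0>0$. Apply {\bf 1} with $t$ a small multiple of $|g|$. For {\bf 3}, take a compactly supported $\omega$ with $\|\pi_0(\omega)\|<1$. Since $n$ steps of $\omega$ cannot lead from $\{\hgt\le1\}$ to $\{\hgt>Cn\}$, the latter set has exponentially small measure.
\end{demo}

\subsection{Parabolic Subgroups and Volumes}\label{sec:parabolic}

In each $G_v$ choose a maximal split torus and a system of positive roots. For each simple root, take a cocharacter on which this root is positive and the other simple roots vanish, and evaluate it at an element of $K_v$ of absolute value greater than $1$. This gives commuting elements $a_1,\dots,a_d\in G$, where $d\ge2$ is the rank. Let $A^+$ be the monoid they generate. The length $|a_1^{n_1}\cdots a_d^{n_d}|$ is comparable to $\sum n_i$, and by the Cartan decomposition $G=\Omega_0A^+\Omega_0^{-1}$ for a compact set $\Omega_0$. For $t\in A^+$, let $e^{\delta(t)}$ be the product of the absolute values of the positive roots at $t$, with multiplicities (absolute values being normalized as moduli of Haar measure).

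Fix $a=a_i$. Let $Z$ be its centralizer, and let
$$Q=\{q\in G: a^{-n}qa^n\text{ is bounded for }n\ge0\}.$$
Then $Q$ is a maximal parabolic subgroup of $G$ with Levi factor $Z$, and $a^{-n}qa^n$ converges for each $q\in Q$. Let $e^{\delta_Q(q)}$ be the modulus of conjugation by $q$ on the unipotent radical. Every continuous homomorphism $Q\to\RR$ is a multiple of $\delta_Q$. On $A^+$ put $\delta_Z=\delta-\delta_Q$. Then $\delta_Z(a)=0$ and $\delta_Z(a_j)>0$ for $j\neq i$. If $B$ is a compact neighborhood of $1$ in $G$, then for $t\in A^+$
\begin{equation}\label{eq:vol}
\vol_G(B\cap tBt^{-1})\asymp e^{-\delta(t)},\qquad \vol_Z(Z\cap B\cap tBt^{-1})\asymp e^{-\delta_Z(t)}.
\end{equation}

Let $\sigma$ be the uniform probability measure on a compact symmetric generating neighborhood $\Sigma$ of $1$ in $Z$. Since $d\ge2$, the group $Z$ is not amenable, so $\|\sigma\|_\reg<1$. Harish-Chandra's estimate for $Z$ reads
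\begin{equation}\label{eq:HC}
\|\sigma*t*\sigma\|_\reg\le C(1+|t|)^Ce^{-\delta_Z(t)/2}\qquad(t\in A^+).
\end{equation}
Let $\nu$ be the probability measure on $G/Q$ invariant under a good maximal compact subgroup, and put $J_g=dg_*\nu/d\nu$, so that $J_{gg'}(\xi)=J_g(\xi)J_{g'}(g^{-1}\xi)$.

\begin{lemma}\label{lem:step}
Let $\Omega\subset G$ be compact. For all $t\in A^+$, $g,\gamma\in G$ and $\alpha\in\{\frac12,1\}$,
$$\sigma\{s: gs\in\Omega,\ gst\in\gamma\Omega\}\le Ce^{-\delta_Z(t)-\alpha\delta_Q(t)}J_\gamma(gQ)^\alpha .$$
\end{lemma}

\begin{demo}
Suppose that the set contains $s_0$. Then it lies in $s_0(Z\cap B\cap tBt^{-1})$ for any $B\supseteq\Omega^{-1}\Omega$, so its measure is at most $Ce^{-\delta_Z(t)}$ by (\ref{eq:vol}). Moreover $\gamma=(gs_0)tx^{-1}$ with $gs_0,x\in\Omega$, so $J_\gamma(gQ)\asymp J_t(Q)=e^{\delta_Q(t)}$.
\end{demo}

\subsection{Totally Disconnected Groups}\label{sec:tdlc}

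Let $H$ be a second countable t.d.l.c.\ group. For an open subgroup $V$ and a compact subgroup $P$, put $h(V|P)=\log[P:V\cap P]$. This behaves like a conditional entropy:
\begin{equation}\label{eq:chain}
\begin{gathered}
h(V\cap V'|P)=h(V|P)+h(V'|V\cap P),\\
h(V|P')\le h(V|P)\quad\text{if }P'\le P.
\end{gathered}
\end{equation}
In particular $h(V|P)\le h(V|V')+h(V'|P)$ when $V'$ is compact and open. If $E$ is a closed subgroup with left Haar measure $\vol_E$, and $V,V'$ are compact open subgroups, put
$$\beta_E(V,V')=\log\frac{\vol_E(V'\cap E)}{\vol_E(V\cap E)}=h(V|V'\cap E)-h(V'|V\cap E).$$
Note that $h(V|V'\cap E)$ is the logarithm of the number of cosets of $V\cap V'$ in $V'$ which meet $E$. Hence, if $E_n$ decreases to $E$, or increases with union dense in $E$, then $h(V|V'\cap E_n)$ and $\beta_{E_n}(V,V')$ are eventually equal to their values for $E$.

If $\Lambda$ is commensurated by a countable group $\Gamma$, then the closure $\RCom\Gamma\Lambda$ of $\Gamma$ in the symmetric group of $\Gamma/\Lambda$ is t.d.l.c., and $\Lambda$ is the preimage of a compact open subgroup \cite[\S3]{SW}.

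A group is {\it locally elliptic} if each of its compact subsets lies in a compact subgroup. This property passes to closed subgroups and extensions. Every $H$ has a largest closed normal locally elliptic subgroup, its {\it locally elliptic radical}, and the quotient by it has trivial radical \cite[\S4.D]{CH}.

\begin{lemma}\label{lem:tdlc}
{\bf 1.} The closure of an increasing union of compact subgroups of $H$ is locally elliptic.

\noindent{\bf 2.} A group of measure preserving automorphisms of $H$ which fixes a non-zero $f\in L^2(H)$ preserves a compact open subgroup.
\end{lemma}

\begin{demo}
{\bf 1.} Let $H'$ be a compactly generated open subgroup of the closure, and $V$ a compact open subgroup of $H'$. A compact symmetric $V$-bi-invariant generating set of $H'$ has the form $FV$, where $F$ is finite and lies in the given dense union. Then $H'=\langle F\rangle V$ is compact.

{\bf 2.} The matrix coefficient of $f$ in the left regular representation is continuous, invariant, and vanishes at infinity. Hence there is an invariant compact neighborhood of $1$. If $V$ is an open subgroup inside it, then $h(V|V')$ is bounded as $V'$ ranges over the orbit of $V$. By the theorem of Bergman and Lenstra \cite{BL}, some invariant subgroup is commensurable with $V$. Its closure is compact and open.
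\end{demo}

\section{Drift and Boundary Subgroups}\label{sec:boundary}

In this section and the next we fix a homomorphism from $\Gamma$ to a second countable t.d.l.c.\ group $H$, which we omit from the notation, and a compact open subgroup $U<H$. Put
$$U_\gamma=\gamma U\gamma^{-1},\quad \ell(\gamma)=h(U|U_\gamma),\quad U(g)=U_{\tau(g)},$$
$$D(g,g')=h(U(g)|U(g'))=\ell(\tau(g)^{-1}\tau(g')).$$
Having finite abelianization, $\Gamma$ preserves Haar measure when acting on $H$ by conjugation. So $\ell$ is symmetric and subadditive, and $D$ is a $\Gamma$-invariant pseudo-metric on $G$. By (F1),
\begin{equation}\label{eq:D}
D(g,gx)\le C(1+|x|+\hgt(g)).
\end{equation}
We regard the left side as a function $D(y,yx)$ of $y=\Gamma g$. For every closed subgroup $E$ we have $|\beta_E(U(g),U(g'))|\le D(g,g')$.

Each $a_i$ is ergodic on $Y$. By Kingman's theorem, $D(y,ya_i^n)/n$ converges in $L^1(Y)$ to a constant $\kappa_i\geq0$, the {\it drift} of $a_i$. We shall need this in the form of a count.

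\begin{lemma}\label{lem:count}
Let $\Omega\subset G$ be compact. For $t\in A^+$ and $R\in\RR$, the number of $\gamma\in\Gamma\cap\Omega t\Omega^{-1}$ with $\ell(\gamma)\ge R$ is at most $Ce^{\delta(t)}\,m\{y:D(y,yt)\ge R-C\}$.
\end{lemma}

\begin{demo}
Fix a compact neighborhood $B$ of $1$, and write $\gamma=x_1tx_2^{-1}$ with $x_1,x_2\in\Omega$. If $g\in x_1(B\cap tBt^{-1})$, then $g\in\Omega B$ and $gt\in\gamma\Omega B$, so $D(g,gt)\ge\ell(\gamma)-C$. These sets of $g$ have volume at least $C^{-1}e^{-\delta(t)}$, and each $g$ lies in boundedly many of them because $\Gamma$ is discrete.
\end{demo}

\subsection{The Boundary Subgroups}

Fix $a=a_i$, with drift $\kappa$, and use the notation of Section~\ref{sec:parabolic}. For $g\in G$ and a compact set $\Omega\subset G$ with non-empty interior, define
$$C_n^\Omega(g)=\bigcap\{U_\gamma:\ \gamma\in\Gamma\cap ga^j\Omega\text{ for some }j\ge n\},$$
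$$E^\Omega(g)=\overline{\bigcup_{n\geq 0}C_n^\Omega(g)},\qquad E(g)=\bigcap_\Omega E^\Omega(g).$$
The last intersection may be taken along an increasing sequence of sets $\Omega$. Thus $E$ is a Borel map from $G$ to the space of closed subgroups of $H$. If $q\in Q$ then $gqa^j\Omega\subseteq ga^j\Omega'$ for some compact $\Omega'$ and all $j\geq0$. Therefore
$$E(\gamma gq)=\gamma E(g)\gamma^{-1}\qquad(\gamma\in\Gamma,\ q\in Q).$$
For almost every $g$, the set $\Gamma\cap ga^j\Omega$ is non-empty for infinitely many $j\geq0$. Then the groups $C^\Omega_n(g)$ are compact, and $E(g)$ is locally elliptic by Lemma~\ref{lem:tdlc}.

For $q\in Q$ and $y=\Gamma g$ put $\beta(y,q)=\beta_{E(g)}(U(g),U(gq))$. This is a cocycle: $\beta(y,qq')=\beta(y,q)+\beta(yq,q')$. The next lemma says that it accounts for all of the drift.

\begin{lemma}\label{lem:flux}
$\int_Y\beta(y,a)\,dm=\kappa$.
\end{lemma}

\begin{demo}
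By dominated convergence it suffices to prove this with $E^\Omega$ in place of $E$. Write $C_n=C_n^\Omega(g)$ and $U_n=U(ga^n)$. The integral in question is the limit of $\int\beta_{C_j}(U_0,U_1)$ as $j\to\infty$. By the invariance of $m$,
$$\sum_{j=1}^n\int\beta_{C_j}(U_0,U_1)=\int\beta_{C_n}(U_0,U_n).$$
Since $|\beta_{C_n}(U_0,U_n)|\le D(g,ga^n)$, and $D(g,ga^n)/n\to\kappa$ in $L^1$, it is enough to show that $\beta_{C_n}(U_0,U_n)\ge D(g,ga^n)-o(n)$ in probability. Now
$$\beta_{C_n}(U_0,U_n)=h(U_0|C_n)-h(U_n|C_n),$$
and the last term is finite, with a law independent of $n$. It remains to bound $h(U_0|C_n)$ from below.

Let $V_j$ be the intersection of $U_j$ with the groups $U_\gamma$, $\gamma\in\Gamma\cap ga^j\Omega$. There are boundedly many such $\gamma$, each at bounded distance from $\tau(ga^j)$, so $h(V_j|U_j)\le C$. Put
$$P_n=V_0\cap\dots\cap V_{n-1}\le U_0,\qquad F_n=\bigcap_{j\ge n}V_j\le C_n.$$
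The finite numbers $e_j=\int h(V_0|V_1\cap\dots\cap V_j)$ decrease to $e_\infty=\int h(V_0|F_1)$. By (\ref{eq:chain}) and the invariance of $m$, the non-negative function $\varepsilon_n=h(P_n|V_n)-h(P_n|F_n)$ has integral $e_1+\dots+e_n-ne_\infty=o(n)$. By (\ref{eq:chain}) again, $h(U_0|V_n)-h(U_0|F_n)\le\varepsilon_n$. Hence
$$h(U_0|C_n)\ge h(U_0|F_n)\ge h(U_0|V_n)-\varepsilon_n\ge D(g,ga^n)-C-\varepsilon_n,$$
as required.
\end{demo}

\subsection{A Lower Bound for the Length Function}

\begin{proposition}\label{prop:lower}
Let $c=\kappa/\delta(a)$. There are a Borel function $W:G\to\RR$, with $W(gq)=W(g)-c\,\delta_Q(q)$ for all $q\in Q$, and a conull set $G'\subseteq G$, such that
\begin{equation}\label{eq:lower}
\ell(\gamma)\ge c\,\delta_Q(q)-W(g)+W(g')
\end{equation}
whenever $g\in G'$, $q\in Q$, $\gamma\in\Gamma$ and $gq=\gamma g'$.
\end{proposition}

\begin{demo}
By (\ref{eq:D}) and Lemma~\ref{lem:gap}, $q\mapsto\beta(\cdot,q)$ is a measurable, hence continuous, cocycle from $Q$ to $L^2(Y)$. Its integral over $Y$ is a homomorphism $Q\to\RR$, which equals $c\,\delta_Q$ by Lemma~\ref{lem:flux}. We claim that the cocycle $b(q)=\beta(\cdot,q)-c\,\delta_Q(q)\in L^2_0(Y)$ is a coboundary.

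Since $a$ commutes with $Z$, we have $(1-\sigma)b(a^n)=(1-a^n)\int b\,d\sigma$. As $\|\pi_0(\sigma)\|<1$, the sequence $b(a^n)$ is bounded, so $b(a)=aw-w$ for some $w\in L^2_0(Y)$. The cocycle $b'(q)=b(q)-qw+w$ vanishes at $a$, whence $a^{-n}b'(q)=b'(a^{-n}qa^n)$. The right side converges in norm, and the left side has constant norm and tends weakly to $0$. So $b'=0$, proving the claim.

Put $W(g)=w(\Gamma g)+\beta_{E(g)}(U(g),U)$. For each $q\in Q$, the claim gives $W(gq)=W(g)-c\,\delta_Q(q)$ almost everywhere. For each $\gamma\in\Gamma$,
$$W(\gamma^{-1}g)=W(g)+\beta_{E(g)}(U,U_\gamma)\le W(g)+\ell(\gamma).$$
After changing $W$ on a null set, the first relation holds everywhere. The second then holds for all $\gamma$ on a conull set $G'$. Together they give (\ref{eq:lower}).
\end{demo}

\section{Vanishing of the Drift}\label{sec:drift}

\begin{theorem}\label{thm:drift}
Suppose that $\ell$ vanishes on a Zariski dense subgroup $\Lambda<\Gamma$ whose projection to every factor $G_v$ of $G$ is unbounded. Then $\kappa_1=\dots=\kappa_d=0$.
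\end{theorem}

Suppose, on the contrary, that $c=\max_j\kappa_j/\delta(a_j)$ is positive. Choose $a=a_i$ attaining the maximum, and let $Z,Q,\sigma,\nu,W$ be the associated objects. We shall construct elements which violate (\ref{eq:lower}). The construction depends on a large integer $L$. All constants are independent of $L$, and $o(\cdot)$ refers to $L\to\infty$.

\subsection{Shortcuts Coming from $\Lambda$}

The space $G/Q$ is a flag variety of one factor $G_v$. By Furstenberg's lemma \cite{Fu}, an unbounded Zariski dense subgroup of $G_v$ preserves no probability measure on it. Hence $\Lambda$ has no almost invariant vectors in the quasi-regular representation $\pi_Q$ on $L^2(G/Q)$. So there are $\eta>0$ and a finitely supported probability measure $\mu$ on $\Lambda$ with $\|\pi_Q(\mu)\|\le e^{-\eta}$.

The support of $\mu^{*L}$ is covered by $O(L^d)$ sets $\Omega_0z\Omega_0^{-1}$, with $z\in A^+$ and $|z|=O(L)$. Fix one of largest mass, and let $\bar\mu$ be the normalized restriction of $\mu^{*L}$ to it. Then $\bar\mu\le CL^d\mu^{*L}$, so
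\begin{equation}\label{eq:eta}
\Big\|\sum_\lambda\bar\mu(\lambda)J_\lambda^{1/2}\Big\|_{L^2(\nu)}=\|\pi_Q(\bar\mu)1\|\le CL^de^{-\eta L}.
\end{equation}

Fix a compactly supported $\psi:G\to[0,1]$ with $\|\psi\|_\Lip<\infty$, equal to $1$ on a neighborhood of $\Omega_0$. Define a function on $Y$ by
\begin{equation}\label{eq:phi}
\phi(\Gamma g)=c_L\sum_{x\in\Gamma g}\ \sum_\lambda\bar\mu(\lambda)\,\psi(x)\,\psi(\lambda^{-1}xz),
\end{equation}
where $c_L$ is chosen so that $\int\phi=1$. It lives on the points from which the move by $z$ follows an element of $\Lambda$. As in the proof of Lemma~\ref{lem:count}, the integral of $\psi(x)\psi(\lambda^{-1}xz)$ over $G$ is at least $C^{-1}e^{-\delta(z)}$ for $\lambda\in\supp\bar\mu$. Hence $c_L\le Ce^{\delta(z)}$ and $\|\phi\|_\Lip\le e^{CL}$. Lemma~\ref{lem:step}, with $\alpha=\frac12$, gives
$$(\sigma\phi)(\Gamma g)\le Ce^{\delta_Q(z)/2}\sum_{x\in\Gamma g\cap(\supp\psi)\Sigma}\ \sum_\lambda\bar\mu(\lambda)J_\lambda(xQ)^{1/2}.$$
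The first sum has boundedly many terms, so by (\ref{eq:eta})
\begin{equation}\label{eq:M}
M:=1+\|\sigma\phi\|_2\le2\|\sigma\phi\|_2\le CL^de^{\delta_Q(z)/2-\eta L}.
\end{equation}

\subsection{The Detour}

Put $r=k^2$ and fix an index $j\ne i$. Let $b$ be the first positive power of $a_j$ with $\|\sigma*b*\sigma\|_\reg\le M^{-r}$. By (\ref{eq:HC}) and (\ref{eq:M}), $|b|=O(L)$ and
\begin{equation}\label{eq:gain}
\delta_Z(b)\le r\,\delta_Q(z)-2r\eta L+O(\log L).
\end{equation}
We show that a detour of type $b$ suffices to reach $r$ successive shortcuts from a definite proportion of $Y$.

Let $s_1,\dots,s_{2r+1}$ be independent with law $\sigma$, and write $\EE$ for the expectation over them. Define elements of $Z$ of length $O(L)$ by
$$u_1=s_1b\,s_2s_3,\qquad u_{l+1}=u_l\,z\,s_{2l+2}s_{2l+3}\quad(1\le l<r).$$

\begin{lemma}\label{lem:tensor}
The function $\Phi=\EE[u_1\phi\otimes\dots\otimes u_r\phi]$ has norm $O(1)$ in $L^2(Y^r)$.
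\end{lemma}

\begin{demo}
Write $\phi=1+(\phi-1)$ in each factor and expand, so that $\Phi=\sum_I\Phi^I$ over $I\subseteq\{1,\dots,r\}$. Here $\Phi^I$ is formed from the functions $\phi_l=\phi-1$ for $l\in I$ and $\phi_l=1$ for $l\notin I$. With $Z$ acting diagonally, we have $\Phi^I=(\sigma*b*\sigma)\Psi_1$, where
$$\Psi_{r+1}=1,\qquad\Psi_l=\sigma\big(\phi_l\otimes z\sigma\Psi_{l+1}\big).$$
Fix the first variable $y$ of $\Psi_l$. By Minkowski's inequality, the $L^2$-norm in the remaining variables is at most $(\sigma|\phi_l|)(y)\,\|\Psi_{l+1}\|$. Integrating over $y$, and using induction, gives $\|\Psi_1\|\le M^{|I|}$.

The vector $\Psi_1$ lies in a copy of $\pi_0^{\otimes|I|}$, so Lemma~\ref{lem:gap} applies. If $|I|\ge k$ then $\|\Phi^I\|\le M^{-r}M^r=1$. If $0<|I|<k$ then $\|\Phi^I\|\le M^{-r/k}M^k=1$. Finally $\Phi^\emptyset=1$.
\end{demo}

\begin{lemma}\label{lem:F}
There are integers $0=n_1<\dots<n_r=O(L)$ such that the non-negative function $F=\EE\prod_{l=1}^ra^{n_l}u_l\phi$ on $Y$ satisfies $\int F=1+o(1)$ and $\int F^2=O(1)$.
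\end{lemma}

\begin{demo}
Let $(u_l')$ be an independent copy of $(u_l)$. The functions $u_l\phi$ and $(u_l\phi)(u'_l\phi)$ have Lipschitz norms at most $e^{C_1L}$ for a constant $C_1$. Put $n_{l+1}=C_2(n_l+L)$. If $\|f_l\|_\Lip\le e^{C_1L}$ for all $l$, then $\prod_{j\le l}a^{n_j}f_j$ has Lipschitz norm at most $e^{C(n_l+L)}$, with $C$ independent of $C_2$. So if the integer $C_2$ is large enough, $r-1$ applications of Lemma~\ref{lem:gap}.2 give
$$\int\prod_la^{n_l}f_l=\prod_l\int f_l+o(1),$$
uniformly in the $f_l$. Taking $f_l=u_l\phi$ gives $\int F=1+o(1)$. Taking $f_l=(u_l\phi)(u_l'\phi)$ gives $\int F^2=\|\Phi\|^2+o(1)$.
\end{demo}

By the Cauchy-Schwarz inequality, we can now fix a relatively compact Borel set $\Omega_1\subset G'$, independent of $L$, such that $W$ is bounded on $\Omega_1$ and
\begin{equation}\label{eq:half}
\int_{\Gamma\Omega_1}F\,dm\ge\tfrac12\qquad\text{for all large }L.
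\end{equation}

\subsection{Proof of Theorem~\ref{thm:drift}}

Put $n_0=0$, and define elements of $A^+$ by
$$t_1=b,\qquad t_{2l}=a^{n_l-n_{l-1}},\qquad t_{2l+1}=z\qquad(1\le l\le r).$$
Note that $t_2=1$. Put $q_j=s_1t_1\cdots s_jt_j$. Since $a$ is central in $Z$, we have $q_{2l}s_{2l+1}=a^{n_l}u_l$. Let $\Omega$ be a compact set containing $\Omega_1\Sigma$ and $(\supp\psi)\Sigma^2$. Define measures $\mu_j$ on $\Gamma$ as follows. For $j=3,5,\dots,2r+1$ let $\mu_j=\bar\mu$. For the other $j$, let $\mu_j$ give mass $e^{-\delta(t_j)}$ to each point of $\Gamma\cap\Omega t_j\Omega^{-1}$. By Lemma~\ref{lem:count}, all of these measures have mass $O(1)$.

Given $g_0\in\Omega_1$, $\boldsymbol\gamma=(\gamma_1,\dots,\gamma_{2r+1})\in\Gamma^{2r+1}$ and $(s_j)$, define $g_j$ by
$$g_{j-1}s_jt_j=\gamma_jg_j.$$
Let $p(g_0,\boldsymbol\gamma)$ be the probability, over $(s_j)$, that $g_{j-1}s_j\in\Omega$ and $g_j\in\Omega$ for all $j$. We claim that
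\begin{equation}\label{eq:words}
F(\Gamma g_0)\le C\sum_{\boldsymbol\gamma}p(g_0,\boldsymbol\gamma)\prod_je^{\delta(t_j)}\mu_j(\gamma_j).
\end{equation}
To see this, fix $(s_j)$ and expand $\prod_l\phi(\Gamma g_0q_{2l}s_{2l+1})$ by (\ref{eq:phi}). A non-zero term is indexed by points $x_l\in\supp\psi$ and elements $\lambda_l$ with $\lambda_l^{-1}x_lz\in\supp\psi$, and is at most $C\prod_le^{\delta(z)}\bar\mu(\lambda_l)$. Put $g_{2l}=x_ls_{2l+1}^{-1}$, $g_{2l+1}=\lambda_l^{-1}x_lz$ and $g_1=g_2s_2^{-1}$. These points determine a sequence $\boldsymbol\gamma$ with $\gamma_{2l+1}=\lambda_l$, for which all the required inclusions hold. Different terms give different sequences, and (\ref{eq:words}) follows.

Write $\gamma=\gamma_1\cdots\gamma_{2r+1}$. The cosets $g_jQ=(\gamma_1\cdots\gamma_j)^{-1}g_0Q$ do not depend on $(s_j)$. We may therefore integrate over $s_{2r+1},\dots,s_1$ in turn, using Lemma~\ref{lem:step} with $\alpha=1$, to get
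$$p(g_0,\boldsymbol\gamma)\prod_je^{\delta(t_j)}\le C\prod_jJ_{\gamma_j}(g_{j-1}Q)=CJ_\gamma(g_0Q).$$
Consider the measure
$$\mathbf m=J_\gamma(g_0Q)\,dg_0\prod_jd\mu_j(\gamma_j)\qquad\text{on }\Omega_1\times\Gamma^{2r+1}.$$
By (\ref{eq:half}), (\ref{eq:words}) and the last inequality, $\mathbf m\{p>0\}\ge C^{-1}$.

On the other hand, for every $\gamma$ and every measurable $X\subseteq G/Q$,
\begin{equation}\label{eq:indep}
\int_{\Omega_1}J_\gamma(g_0Q)\,1_X(\gamma^{-1}g_0Q)\,dg_0\le C\nu(X).
\end{equation}
Fix $\varepsilon>0$. For $j=1$ and for even $j$, the element $t_j$ is a power of one of $a_1,\dots,a_d$ and has length $O(L)$. By Lemma~\ref{lem:count} and the maximality of $c$, the set of $\gamma_j$ with $\ell(\gamma_j)\ge c\,\delta(t_j)+\varepsilon L$ has $\mu_j$-measure $o(1)$. Moreover, $W$ is bounded on the intersection of $\Omega$ with any one coset of $Q$, so the set
$$X_L=\{gQ:\ g\in\Omega,\ W(g)<-\varepsilon L\}$$
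has $\nu$-measure $o(1)$. By (\ref{eq:indep}), the pairs $(g_0,\boldsymbol\gamma)$ which involve one of these exceptional $\gamma_j$, or for which $\gamma^{-1}g_0Q\in X_L$, have $\mathbf m$-measure $o(1)$.

So for large $L$ there is a pair with $p>0$ and $\gamma_j\in\supp\mu_j$ which is not exceptional. Choose $s_j\in\Sigma$ satisfying the inclusions, and put $q=q_{2r+1}$ and $g'=g_{2r+1}$. Then $g_0q=\gamma g'$ and $W(g')\ge-\varepsilon L$. Since $\ell$ vanishes at the elements $\gamma_{2l+1}\in\Lambda$, subadditivity gives
$$\ell(\gamma)\le c\,\delta(b)+c\,n_r\delta(a)+(r+1)\varepsilon L,$$
whereas (\ref{eq:lower}) gives
$$\ell(\gamma)\ge c\,\delta_Q(b)+c\,n_r\delta(a)+c\,r\,\delta_Q(z)-\varepsilon L-O(1).$$
Thus $c\,(r\delta_Q(z)-\delta_Z(b))\le(r+2)\varepsilon L+O(1)$. For small $\varepsilon$ and large $L$ this contradicts (\ref{eq:gain}).\done

\section{From Zero Drift to Invariant Subgroups}\label{sec:bounded}

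When all the drifts vanish, the Cartan decomposition, (\ref{eq:D}) and the triangle inequality give
\begin{equation}\label{eq:sublinear}
\int_YD(y,yx)\,dm=o(|x|)\qquad\text{as }x\to\infty\text{ in }G.
\end{equation}
Normalize Haar measure on $H$ so that $U$ has volume $1$. In the conjugation representation of $\Gamma$ on $L^2(H)$ we then have $\langle\gamma1_U,1_U\rangle=e^{-\ell(\gamma)}$.

\subsection{Proof of Theorem~\ref{thm:outer}}

We may assume that $\Delta$ is generated by $\Theta$ and $\varphi(\Gamma)$. Let $H=\RCom\Delta\Theta$ and let $U$ be the closure of $\Theta$. Theorem~\ref{thm:drift} applies, so (\ref{eq:sublinear}) holds. In the representation of $G$ induced from $L^2(H)$, the vector $f:g\mapsto1_{U(g)}$ satisfies
$$\langle xf,f\rangle=\int_Ye^{-D(y,yx)}dm\ge e^{-o(|x|)}$$
by Jensen's inequality. Hence no compactly supported probability measure on $G$ acts with norm less than $1$. Under (c) the group $G$ has property (T), so it has a non-zero invariant vector. Therefore $\Gamma$ has one in $L^2(H)$. By Lemma~\ref{lem:tdlc} it normalizes a compact open subgroup, whose preimage in $\Delta$ is commensurable with $\Theta$.\done

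\subsection{Subgroups Unbounded at Every Place}

An infinite commensurated subgroup of $\Gamma$ is Zariski dense, because the identity component of its Zariski closure is normalized by $\Gamma$.

\begin{proposition}\label{prop:unbounded}
A commensurated subgroup $\Lambda<\Gamma$ whose projection to every factor of $G$ is unbounded has finite index.
\end{proposition}

Let $H=\RCom\Gamma\Lambda$ and let $U$ be the closure of $\Lambda$. By the NST, it suffices to find a compact open normal subgroup of $H$. In case (c) this has just been done. Otherwise $G$ has at least two factors, and we group them as $G=G_1\times G_2$. By Theorem~\ref{thm:drift}, (\ref{eq:sublinear}) holds. The first lemma makes it uniform.

\begin{lemma}\label{lem:uniform}
$\ell(\gamma)=o(|\gamma|)$ as $\gamma\to\infty$ in $\Gamma$.
\end{lemma}

\begin{demo}
Write $\gamma=\gamma_1\gamma_2$ with $\gamma_i\in G_i$, and $n=|\gamma|$. Call a random variable {\it negligible} if it is $o(n)$ in probability. By (\ref{eq:sublinear}), $D(y,yx)$ is negligible whenever $y$ has a density bounded in $L^2(Y)$, and $x$ is independent of $y$ with $|x|=O(n)$.

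Let $B$ be a compact neighborhood of $1$ in $G$, and let $g$ be uniform in $B\cap\gamma B\gamma^{-1}$. The density of $\Gamma g$ has $L^2$-norm at most $e^{Cn}$. Let $\sigma_i$ be uniform on a compact symmetric generating neighborhood of $1$ in $G_i$, and let $x_1,x_2$ be independent, of each other and of $g$, with laws $\sigma_i^{*\lceil C_1n\rceil}$. If $C_1$ is large then, by Lemma~\ref{lem:gap}, $\Gamma gx_2$ and $\Gamma g\gamma_1x_1$ have densities bounded in $L^2$. Consider the chain
$$g,\quad gx_2,\quad gx_2\gamma_1x_1=g\gamma_1x_1x_2,\quad g\gamma_1x_1,\quad g\gamma_1x_1\gamma_2=g\gamma x_1,\quad g\gamma .$$
By the first paragraph, its three middle steps have negligible $D$-length.

For the first step, fix $g\in B$. Write $x_2=sx'$, where $s$ is the first increment, and let $u$ be independent with law $\sigma_1$. The points $gus$ and $gusx'=gx_2u$ have bounded densities on $Y$. So the distance between them is negligible, and by (\ref{eq:D}) so are their distances from $g$ and $gx_2$ respectively. The last step is treated in the same way, because $g\gamma\in\gamma B$. Hence $D(g,g\gamma)=\ell(\gamma)+O(1)$ is negligible.
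\end{demo}

The group $H$ is compactly generated and unimodular, since $\Gamma$ is dense. Let $\Xi\supseteq U$ be a compact, symmetric, $U$-bi-invariant generating set of $H$, and let $\omega$ be the uniform probability measure on $\Xi$. Partition $\Xi$ into the non-empty open sets of the form $sU\cap Us'$. Choose an element of $\Gamma$ mapping into each part, and give it the $\omega$-measure of that part. This defines a finitely supported probability measure $\mu$ on $\Gamma$ which has the same images as $\omega$ in $H/U$ and in $U\backslash H$.

\begin{lemma}\label{lem:T}
$H$ has property {\rm (T)}.
\end{lemma}

\begin{demo}
We use two theorems of Shalom. First, a compactly generated group without property (T) has a unitary representation with non-zero reduced first cohomology \cite[Theorem~6.1]{Sh}. Second, a unitary representation of $\Gamma$ with non-zero reduced first cohomology has a non-zero subrepresentation which extends continuously to $G$ \cite[Theorem~4.1]{Sh}. (For non-uniform lattices the hypotheses of the latter are verified in \cite[\S2]{Sh}.)

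Suppose that $H$ does not have (T), and take a cocycle $b$, in a representation $\pi$, which is not a limit of coboundaries. As ${\rm Hom}(H,\RR)=0$, we may assume that $\pi$ has no invariant vectors. We may also assume that $b$ vanishes on $U$, and that it is orthogonal in $L^2(\omega)$ to the coboundaries of $U$-fixed vectors. For any vector $f$,
\begin{equation}\label{eq:harm}
\langle b(s),sf-f\rangle=-\langle b(s^{-1})+b(s),f\rangle.
\end{equation}
Integrating this with the $U$-fixed vector $f=\int b\,d\omega$ shows that $\int b\,d\omega=0$. Since $b(s)$ depends only on $sU$, it follows that $\int b(s)\,d\mu=\int b(s^{-1})\,d\mu=0$. By (\ref{eq:harm}), the restriction of $b$ to $\Gamma$ is orthogonal in $L^2(\mu)$ to {\it all} coboundaries. It is not zero in $L^2(\mu)$, so it is non-trivial in reduced cohomology.

Hence a non-zero subrepresentation of $\pi|_\Gamma$ extends to $G$. Passing to a smaller one, we may assume that each factor $G_v$ either acts trivially or has no invariant vectors. The latter happens for some $v$, because $\Gamma$ is dense in $H$. Take $\lambda_n\in\Lambda$ tending to infinity in this $G_v$. By the Howe-Moore theorem, $\pi(\lambda_n)\to0$ weakly on the subrepresentation. But a subsequence converges in the compact group $U$, so it converges strongly to a unitary operator. This is a contradiction.
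\end{demo}

\noindent{\bf Proof of Proposition~\ref{prop:unbounded}.} Let $H$ act on $L^2(H)$ by conjugation. The operators $\omega$ and $\mu$ agree on the space of $U$-fixed vectors, and preserve it. By Lemma~\ref{lem:uniform},
$$\langle\omega^n1_U,1_U\rangle=\sum_\gamma\mu^{*n}(\gamma)e^{-\ell(\gamma)}\ge e^{-o(n)}.$$
So $\omega$ has norm $1$, and by Lemma~\ref{lem:T} there is a non-zero invariant vector. Lemma~\ref{lem:tdlc} gives a compact open normal subgroup.\done

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:adelic}}\label{sec:proof}

\subsection{Finite $S$}

Let $\Lambda<\Gamma$ be infinite and commensurated, and let $T$ be the set of places in $S$ at which $\Lambda$ is unbounded. It is non-empty because $\Gamma$ is discrete in $G$. It contains every isotropic archimedean place $v$. Indeed, otherwise the closure of $\Lambda$ in $G_v$ is an infinite compact Lie group whose Lie algebra is normalized by $\Gamma$. By Borel density this Lie algebra is an ideal, which is impossible.

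For each isotropic $v\in S\setminus T$ choose a compact open subgroup of $G_v$ containing $\Lambda$. For a set $T'$ with $T\subseteq T'\subseteq S$, let $\Gamma_{T'}$ consist of the elements of $\Gamma$ lying in the chosen subgroups at all isotropic places of $S\setminus T'$. This group is $(T'\cup V^\infty)$-arithmetic and contains $\Lambda$. We claim that
\begin{equation}\label{eq:claim}
[\Gamma_T:\Lambda]<\infty.
\end{equation}
If $\Gamma_T$ has rank at least $2$, this is Proposition~\ref{prop:unbounded} for $\Gamma_T$.

\subsection{The Rank One Case}\label{sec:rankone}

Suppose now that $T=\{v_1\}$ and that $G_1=G_{v_1}$ has rank one. Then (a) or (b) holds, so $\Gamma_T$ is finitely generated. Choose another isotropic place $v_2\in S$, which is necessarily finite, and replace $\Gamma$ by $\Gamma_{\{v_1,v_2\}}$. Thus $G=G_1\times G_2$, and $\Gamma$ is dense in $G_2$.

\begin{lemma}\label{lem:open}
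The closure $\bar\Lambda$ of $\Lambda$ in $G_2$ is open.
\end{lemma}

\begin{demo}
In case (a), the Lie algebra of $\bar\Lambda$ over $\QQ_p$ is non-zero and normalized by $\Gamma$, so it is the whole Lie algebra. In case (b) the group $\GG$ is of type $A$, and we use Pink's theorem \cite[Theorem~0.2]{Pi}. It attaches to the compact Zariski dense group $\bar\Lambda$ a unique closed subfield $F\subseteq K_{v_2}$ and $F$-form of $\GG$, such that $\bar\Lambda$ maps into the $F$-points of the adjoint group and its closed commutator subgroup is open in $\GG(F)$. These data do not change on passing to an open subgroup of $\bar\Lambda$. So conjugation by $\Gamma$ preserves the $F$-form, that is, $\Gamma$ maps into the $F$-points of the adjoint group. By density, $F=K_{v_2}$.
\end{demo}

Let $H_0$ be the closure of $\Gamma$ in $(\RCom\Gamma\Lambda)\times G_2$. The closure $U_0$ of $\Lambda$ is a compact open subgroup whose preimage in $\Gamma$ is $\Lambda$. Let $\bar G_2$ be the simple group $G_2/{\rm center}$. By Lemma~\ref{lem:open}, the projection $\rho:H_0\to\bar G_2$ is open and onto.

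\begin{proposition}\label{prop:kernel}
The kernel of $\rho$ is locally elliptic.
\end{proposition}

\begin{demo}
The locally elliptic radical of $H_0$ lies in $\ker\rho$. Let $H$ be the quotient by this radical, $U$ the image of $U_0$, and $N$ the kernel of the induced map $\rho:H\to\bar G_2$. The locally elliptic radical of $N$ is normal in $H$, and hence trivial. We must show that $N=1$.

Apply Section~\ref{sec:boundary} to $(H,U)$ and an element $a=a_i$ lying in $G_2$. Indices do not increase under $\rho$, and $\tau(g)^{-1}\tau(ga^n)$ differs from $a^n$ by factors which are bounded in probability. So (\ref{eq:vol}) shows that the drift of $a$ is at least $\delta(a)>0$. By Lemma~\ref{lem:flux}, $E(g)\neq1$ on a set of positive measure.

Since $Q$ contains $G_1$ and the center, we may view $E$ as a function on $\bar G_2$. The measurable map $x\mapsto x^{-1}E(\rho(x))x$ on $H$ is invariant under left translation by the dense subgroup $\Gamma$. It is therefore essentially constant, and its value is a non-trivial locally elliptic closed subgroup $E_0$. Replacing $x$ by $xn$, we see that every $n\in N$ normalizes $E_0$. Thus $E_0\cap N$ is locally elliptic and normal in $N$, so $[E_0,N]\subseteq E_0\cap N=1$. The centralizer $N^\perp$ of $N$ is then a closed normal subgroup of $H$ with non-trivial image in $\bar G_2$. Hence $\rho(N^\perp)=\bar G_2$ and $H=NN^\perp$.

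The preimage in $\Gamma$ of the open subgroup $UN^\perp$ is commensurated. It contains $\Lambda$ and is dense in $\bar G_2$, so it is unbounded at both places. By Proposition~\ref{prop:unbounded} it has finite index. So $H/N^\perp\cong N/N_0$ is compact, where $N_0=N\cap N^\perp$.

The group $N_0$ is central in $H$. It has no non-trivial compact subgroup, so it is discrete and torsion free. The group $H/N_0$ is an extension of $\bar G_2$ by a compact group, so its continuous cohomology $H^2(H/N_0,\RR)$ vanishes \cite[Chapter~X]{BoW}. Consequently every homomorphism $N_0\to\RR$ extends continuously to $H$. Since the dense subgroup $\Gamma$ has finite abelianization, $N_0=1$. Then $N$ is compact, hence trivial.
\end{demo}

It follows that $\rho^{-1}(\rho(U_0))$ is locally elliptic. It contains the image of a finite index subgroup of $\Gamma_T$, which is finitely generated. This subgroup and $U_0$ therefore generate a compact group, in which $U_0$ has finite index. This proves (\ref{eq:claim}), and with it Theorem~\ref{thm:main} for finite $S$.

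\subsection{Infinite $S$}\label{sec:infinite}

Let $S$ be arbitrary and let $\Lambda<\Gamma$ be infinite and commensurated. Torsion elements of $GL_N(K)$ have bounded order, so the Zariski dense group $\Lambda$ has an element of infinite order. Hence $\Lambda\cap\GG(\OO_{S_0})$ is infinite for some finite set $V^\infty\subseteq S_0\subseteq S$ of rank at least $2$. By the finite case, $\Lambda$ contains an infinite $T$-arithmetic subgroup $\Lambda_1$, for some $V^\infty\subseteq T\subseteq S_0$.

The rest is the argument of \cite[Lemma~2.8]{LZ} and \cite[\S6.2]{SW}. Take closures in the restricted product of the $\GG(K_v)$ over $v\notin T$. By strong approximation $\bar\Lambda_1$ is compact and open, so $\bar\Lambda$ is open. Let $T'\subseteq S\setminus T$ be the set of places outside $T$ at which $\Lambda$ is unbounded. For $v\in T'$ the projection of $\bar\Lambda$ is open and unbounded, so it is all of $\GG(K_v)$ \cite{Pr}. It normalizes the open subgroup $\bar\Lambda\cap\GG(K_v)$, whence $\GG(K_v)\subseteq\bar\Lambda$. At the other places the projection is compact, and at almost all of them it equals the maximal compact subgroup $\GG(\OO_v)$. Thus $\GG(K)\cap\bar\Lambda$ is $(T\cup T')$-arithmetic. It equals $\Lambda\cdot(\GG(K)\cap\bar\Lambda_1)$, and $\Lambda_1$ has finite index in $\GG(K)\cap\bar\Lambda_1$. So $\Lambda$ is $(T\cup T')$-arithmetic, and Theorem~\ref{thm:main} is proved.\done

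\subsection{Proof of Theorem~\ref{thm:adelic}, and a Question}

Let $U<H$ be compact and open, and $\Lambda=\varphi^{-1}(U)$. If $\Lambda$ is finite, then so is $U$ by density, and {\bf 1} holds. Otherwise $\Lambda$ is $S'$-arithmetic by Theorem~\ref{thm:main}. Let $G''$ be the restricted product of the $\GG(K_v)$ over the isotropic places in $S\setminus S'$. By strong approximation $\Gamma$ is dense in $G''$. Let $H'$ be the closure of $\Gamma$ in $H\times G''$. Compact open subgroups of $H$ and of $G''$ have commensurable preimages in $\Gamma$. Hence both projections of $H'$ are proper, so they are onto with compact kernels. Compact normal subgroups of $G''$ are central, and the center is compact. So $H'\to G''/{\rm center}$ factors through $H$ with compact kernel, which is {\bf 2}.\done

Theorem~\ref{thm:main} does not cover function fields when $S$ contains a place of rank one and either the characteristic is $2$ or $\GG$ is $K$-isotropic. In the isotropic case the lattice $\Gamma_T$ of Section~\ref{sec:rankone} is not finitely generated, so the last step of that section does not apply. The simplest instance is the following.

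\medskip
\noindent{\bf Question.} Let $\Lambda<SL_2(\mathbb F_q[t])$ be commensurated by $SL_2(\mathbb F_q[t,t^{-1}])$, and suppose that it meets every finitely generated subgroup of $SL_2(\mathbb F_q[t])$ in a subgroup of finite index. Does $\Lambda$ have finite index in $SL_2(\mathbb F_q[t])$?

\end{document}
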